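\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\TT}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\tilde}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\Fl}{Fl}

\begin{document}
\title[Rigidity for arbitrary critical exponents]{The rigidity problem for multicritical circle maps with arbitrary exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider two $C^{2+\eps}$ circle homeomorphisms with an irrational rotation number and finitely many critical points, whose exponents are arbitrary real numbers greater than one. We prove that a conjugacy which matches the critical points and their exponents is a $C^1$ diffeomorphism, and is $C^{1+\alpha}$ at the critical points with a universal $\alpha$. Its derivative is H\"older on the whole circle if the return times grow at most exponentially, and this condition cannot be weakened.
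\end{abstract}
\maketitle

\noindent{\bf Foreword.}
The rigidity conjecture for critical circle maps goes back to the numerical work of the early 1980's. It predicts that the rotation number and the order of the critical point determine such a map up to a smooth change of coordinates. The known proofs pass through holomorphic dynamics, and this has tied the subject to odd integer exponents and their small perturbations. We give a proof by real methods, which has no such limitation.

\medskip
\noindent{\bf Main Theorem.} {\sl Let $f$ and $g$ be multicritical circle maps of class $C^{2+\eps}$ with an irrational rotation number. A conjugacy which carries the critical points of $f$ onto those of $g$ and preserves their exponents is a $C^1$ diffeomorphism. It is $C^{1+\alpha}$ at every critical point, where $\alpha>0$ depends only on $\eps$ and on the exponents.}

\medskip
For analytic maps with one cubic critical point, $C^{1+\alpha}$ smoothness at that point is due to de~Faria and de~Melo \cite{dFdM2} for bounded type, and to Khmelev and Yampolsky \cite{KY} for all irrational rotation numbers. Khanin and Teplinsky \cite{KT} deduced global $C^1$ smoothness. For one critical point of odd integer order, Guarino and de~Melo \cite{GdM} treated $C^3$ maps of bounded type. Guarino, Martens and de~Melo \cite{GMdM} treated $C^4$ maps of any type, and listed as open the cases of $C^3$ maps of unbounded type, of $C^{2+\eps}$ maps, and of non-integer exponents. Gorbovickis and Yampolsky \cite{GY1} reached exponents close to odd integers, for bounded type. With several critical points, rigidity was known for bounded type when the maps are analytic, or $C^3$ and bi-cubic \cite{ESY,EG,GY2}; see \cite{E} for a conditional result on bicritical maps of unbounded type. The Main Theorem settles the three cases listed in \cite{GMdM}, as well as the $C^1$ rigidity conjecture of Estevez and de~Faria \cite[Conjecture 6.1]{EdF}.

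\section{Preliminaries}

\noindent{\bf Some notations.}
The circle is $\TT=\mathbb R/\mathbb Z$. Differences of nearby points are computed in the lift, $[x,y]$ is the short arc joining them, and $|J|$ is the length of $J$. We fix $\eps\in(0,1)$ and put $P_\ell(x)=x|x|^{\ell-1}$.

A constant is {\it universal} if it depends only on $\eps$ and on the list of critical exponents. The symbols $\lesssim$ and $\asymp$ involve universal constants. They are asserted at all sufficiently small scales, and how small may depend on the maps. The constants in $O(\cdot)$ may depend on the maps. The letters $C>1$, $\gamma>0$ and $\lambda<1$ denote universal constants which may change from line to line.

We use the standard properties of a quasisymmetric map $k$ of an interval $T$: its inverse is quasisymmetric, and $(|J|/|T|)^{1/\gamma}\lesssim |kJ|/|kT|\lesssim(|J|/|T|)^\gamma$ for $J\subset T$ if the quasisymmetry constant is universal.

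\subsection{Statements of the results}
\begin{defn}
A {\it multicritical circle map of class $C^{2+\eps}$} is an orientation preserving homeomorphism $f$ of $\TT$ which is a local $C^{2+\eps}$ diffeomorphism outside a finite non-empty set $\Crit(f)$. Near each $c\in\Crit(f)$ we require that $f=\phi_2\circ P_\ell\circ\phi_1$, where $\phi_1,\phi_2$ are increasing local $C^{2+\eps}$ diffeomorphisms, $\phi_1(c)=0$, and $\ell=\ell(c)>1$ is a real number, the {\it exponent} of $c$.
\end{defn}

Throughout, $f$ and $g$ are two such maps with an irrational rotation number $\rho$, whose convergents are $p_n/q_n$. The orientation preserving homeomorphism $h$ satisfies $h\circ f=g\circ h$, maps $\Crit(f)$ onto $\Crit(g)$, and preserves the exponents. Such an $h$ exists exactly when $f$ and $g$ have the same signature in the sense of \cite{EdF}. With one critical point this just means that the rotation numbers and the exponents agree.

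\begin{thm}\label{local}
There is a universal $\alpha>0$ such that at every $c\in\Crit(f)$ the derivative $h'(c)$ exists, is positive, and
$$h(x)=h(c)+h'(c)(x-c)+O(|x-c|^{1+\alpha}).$$
\end{thm}

\begin{thm}\label{global}
The conjugacy $h$ is a $C^1$ diffeomorphism, and the oscillation of $\log h'$ on any arc $[x,f^{q_n}(x)]$ is $O(\lambda^n)$. If
\begin{equation}\label{arith}
\sup_{n\ge1}\tfrac1n\log q_n<\infty,
\end{equation}
then $h$ is a $C^{1+\alpha'}$ diffeomorphism for some $\alpha'>0$.
\end{thm}

\begin{cor}\label{ren}
The renormalizations of $f$ and $g$ at corresponding critical points approach each other in the uniform distance at a universal geometric rate.
\end{cor}

Condition (\ref{arith}) holds for all numbers of bounded type, and for almost every $\rho$ by the Khinchin--L\'evy theorem. It is implied by the first of the three conditions which define the class of rotation numbers in \cite{dFdM1}. Examples without H\"older derivative were found for special rotation numbers by de~Faria and de~Melo \cite{dFdM1} and, in the analytic class, by Avila \cite{Av}. For smooth maps, (\ref{arith}) is the exact threshold:

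\begin{thm}\label{sharp}
Suppose that $f$ is of class $C^\infty$ (that is, so are $\phi_1,\phi_2$, and $f$ off $\Crit(f)$), and that (\ref{arith}) fails. Then there are $g$ of class $C^\infty$ and $h$ as above such that $h'$ is not H\"older continuous with any exponent.
\end{thm}

\subsection{A normal form and two distortion functions}
Let $f_0$ be a homeomorphism which equals $c+P_{\ell(c)}(x-c)$ near each $c\in\Crit(f)$, and is a local $C^\infty$ diffeomorphism elsewhere. Conjugate $f$ by a circle diffeomorphism which equals $c+\phi_1$ near each $c$, and treat $g$ in the same way. This does not affect the theorems, and allows us to assume that
\begin{equation}\label{normal}
f=\phi\circ f_0,\qquad g=\Phi\circ g_0,
\end{equation}
where $\phi$ and $\Phi$ are $C^{2+\eps}$ diffeomorphisms of $\TT$.

For an increasing map $k$ put
$$b_k(x,y)=\log\frac{k(x)-k(y)}{x-y},\qquad \chi_k(x,y)=\log k'(x)+\log k'(y)-2b_k(x,y).$$
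Both functions obey the chain rule. The Liouville measure $d\cL=dx\,dy/(x-y)^2$ pulls back under $k\times k$ to $e^{\chi_k}d\cL$, and
\begin{equation}\label{three}
\log k'(x)-b_k(x,y)-b_k(x,z)+b_k(y,z)=\tfrac12\big(\chi_k(x,y)+\chi_k(x,z)-\chi_k(y,z)\big).
\end{equation}
For a $C^{2+\eps}$ diffeomorphism $k$, the function $\chi_k$ is $C^{1+\eps}$ and vanishes on the diagonal together with its gradient. In particular $\chi_k=O(|x-y|^{1+\eps})$.

For the power map, put $t=\log|x|$, $r=\log|x/y|$, and
$$\sigma_\ell(r)=\frac{\ell^2}{4\sinh^2(\ell r/2)},\qquad \tl\sigma_\ell(r)=\frac{\ell^2}{4\cosh^2(\ell r/2)}.$$
If $xy>0$ then $d\cL=\sigma_1(r)\,dt\,dr$ and $\chi_{P_\ell}=\log(\sigma_\ell(r)/\sigma_1(r))$. This is a smooth even function of $r$, which is $\asymp-r^2$ for bounded $r$ and is never positive. If $xy<0$, the same two formulas hold with $\tl\sigma$ in place of $\sigma$.

\section{The geometry of the closest returns}
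For $C^3$ maps the material of this section is essentially known. The ideas are those of Yoccoz \cite{Yoc}, \'Swi\c{a}tek \cite{Sw} and Herman \cite{H}; see \cite{dFdM1,EdF,EdFG} for the real bounds and for quasisymmetric rigidity, and \cite{KT} for asymptotics near an almost parabolic point. We give proofs, since we need these facts in lower smoothness.

\subsection{Real bounds}
Let $\mu$ be the invariant probability measure of $f$, and put
$$d(x,y)=\mu[x,y],\quad \delta_n=|q_n\rho-p_n|,\quad I_n(x)=[x,f^{q_n}(x)],\quad s_n(x)=|I_n(x)|.$$
Then $\mu(I_n(x))=\delta_n>2\delta_{n+2}$. Any $q_{n+1}$ consecutive points of an orbit cut $\TT$ into arcs of measure between $\delta_n$ and $2\delta_n$. We call $T$ an {\it $n$-arc} if $\delta_n\le\mu(T)\lesssim\delta_n$. Any $Cq_{n+1}$ consecutive images of an $n$-arc have bounded overlap.

\begin{lem}\label{real}
The map $f$ is conjugate to the rotation, and the following hold for large $n$.
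\begin{itemize}
\item[(a)] $|T|\asymp s_n(x)$ for every $n$-arc $T\ni x$.
\item[(b)] If $T$ is an $n$-arc and $0\le j\lesssim q_{n+1}$, then $f^j|_T$ is quasisymmetric with a universal constant, and $|f^jJ|/|f^jT|\lesssim|J|/|T|$ for $J\subset T$.
\item[(c)] $s_{n+k}(x)\lesssim\lambda^ks_n(x)$ for $k\ge0$.
\item[(d)] $s_{n+1}(c)\asymp s_n(c)$ for $c\in\Crit(f)$.
\item[(e)] $s_n(x)\lesssim s_n(c)^\gamma(s_n(c)+|x-c|)^{1-\gamma}$ for $x$ near $c\in\Crit(f)$.
\end{itemize}
\end{lem}

\begin{proof}
For consecutive arcs $L,M,R$ put $\Cr=|L||R|/(|L\cup M||M\cup R|)$. The map $P_\ell$ does not increase $\Cr$ on either side of $0$, since its Schwarzian derivative is negative. Across $0$ it increases $\Cr$ at most by a universal factor, since $|P_\ell J|\asymp|J|\max_J|x|^{\ell-1}$. A $C^{2+\eps}$ diffeomorphism changes $\log\Cr$ by $O(|T|^{1+\eps})$, where $T=L\cup M\cup R$. So, if $\mu(T)\lesssim\delta_n$ and $0\le j\lesssim q_{n+1}$, bounded overlap gives
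\begin{equation}\label{cri}
\Cr(f^jL,f^jM,f^jR)\le C\exp\Big(O\Big(\sum_{i\le j}|f^iT|^{1+\eps}\Big)\Big)\Cr(L,M,R).
\end{equation}
The factor here is $O(1)$. We first run the argument below with constants depending on $f$. It gives $\max s_n\to0$, so there are no wandering intervals. The sum in (\ref{cri}) then tends to $0$, and a second run gives universal constants.

Let $F=f^{q_n}$, and let $x_*$ minimize $s_n$. The triple $F^{-1}I,I,FI$ has $\Cr\ge1/4$ for $I=I_n(x_*)$. By (\ref{cri}) it has $\Cr\gtrsim1$ for $I=I_n(f^{-j}x_*)$, $0\le j\lesssim q_{n+1}$; that is, both neighbors of such an $I$ have length $\gtrsim|I|$. Given $x$ and a bounded $k$, choose $y=f^{-j}x_*$ with $kq_n\le j<kq_n+q_{n+1}$ and $d(x,y)\le2\delta_n$. The arcs $I_n(F^iy)$, $|i|\le k$, are then commensurable. Hence all $n$-arcs of measure at least $3\delta_n$ within $d$-distance $C\delta_n$ of $x$ are commensurable.

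Let $T$ be such an arc, and let $L,M$ be adjacent arcs in $T$. Apply (\ref{cri}) with $R$ reaching $3\delta_n$ beyond $T$. We get
$$|f^jL|/|f^j(L\cup M)|\lesssim|L|/|L\cup M|,$$
for either order of $L$ and $M$. This shows that the inverse of $f^j|_T$ is quasisymmetric. Letting $M$ also reach $3\delta_n$ beyond $T$ gives the Lipschitz bound in (b). In particular $F$ is uniformly Lipschitz, so $|T|\lesssim s_n(x)+s_n(Fx)+s_n(F^2x)\lesssim s_n(x)$. This proves (a) and (b). The arc $I_n(x)$ contains $I_{n+2}(x)$ and the commensurable arc $I_{n+2}(f^{q_{n+2}}x)$, which proves (c).

Put $t=s_{n+1}(c)/s_n(c)\lesssim1$. The first iterate of $f$ is a power law at $c$, and (b) applies to the remaining ones. Hence $s_{n+1}(f^{q_{n+1}}c)\lesssim t^\ell s_n(c)$. By (a) the left side is $\asymp ts_n(c)$, so $t\gtrsim1$, which is (d).

Finally, let $k\le n$ be maximal with $d(x,c)\le\delta_k$. Then $s_k(c)\asymp s_n(c)+|x-c|$, and $s_n(x)\lesssim\lambda^{n-k}s_k(c)$. By (d), $\lambda^{n-k}\lesssim(s_n(c)/s_k(c))^\gamma$. This proves (e).
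\end{proof}

Let $T$ be an $n$-arc. For those $T_i=f^i(T)$, $0\le i\le q_{n+1}$, which lie in a fixed small neighborhood of $c\in\Crit(f)$, put $r_i=\min(1,|T_i|/\dist(T_i,c))$. Boundedly many $T_i$ come within $s_n(c)/C$ of $c$. Each dyadic range of larger distances contributes $\lesssim1$ to $\sum r_i$. By (d) and (e) we obtain
\begin{equation}\label{sums}
\sum r_i=O(n),\qquad\sum r_i^2\lesssim1,\qquad\sum_{\dist(T_i,c)\ge s}r_i^2\lesssim(s_n(c)/s)^\gamma\quad(s\ge s_n(c)).
\end{equation}

\subsection{Almost parabolic returns}
Let $F=f^{q_{n+1}}$. Its critical points cut $\TT$ into arcs of measure at most $2\delta_n$, which we call {\it $n$-bridges}. The {\it depth} of a point is
$$\dep_n(x)=\max\big(1,\;d(x,\Crit F)/\delta_{n+1}\big).$$
The conjugacy $h$ preserves bridges and depths.

\begin{lem}\label{parab}
We have $s_{n+1}(x)\asymp s_n(x)\dep_n(x)^{-2}$. Moreover, let $W$ be an $n$-bridge, $m=\min_Ws_{n+1}$, and $L=\mu(W)/\delta_{n+1}$. If $x\in W$ has depth $j>1$, then
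$$\log s_{n+1}(x)=\log m-2\log\sin(\pi j/L)+O(j^{-\eps}).$$
\end{lem}

\begin{proof}
Rescale so that $s_n\asymp1$ on $W$, and orient the line so that $v(x)=F(x)-x$ is positive. By Lemma~\ref{real}(b),(d), $v\asymp1$ at the ends of $W$. Since $F$ is Lipschitz, $v\asymp1$ within a universal distance $2\varkappa$ of the ends. If $m$ exceeds a small universal constant, to be chosen below, then $L\lesssim1$ and there is nothing to prove. Otherwise let $W'$ be $W$ with a piece of length $\varkappa$ removed at each end. We claim that on $W'$
\begin{equation}\label{Fbounds}
F'\asymp1,\qquad\|F\|_{C^{2+\eps}}\lesssim1,\qquad\chi_F(x,y)\le-|x-y|^2/C+o(1)\quad(n\to\infty).
\end{equation}

By Lemma~\ref{real}(b), $\dist(f^iW',\Crit f)\gtrsim|f^iW'|$ for $i<q_{n+1}$. Write $F$ as a composition of the maps $f_0$ and $\phi$, and rescale all the intermediate images of $W'$ to unit length. The function $\chi$ of a power-law factor has $C^{1+\eps}$ norm $\lesssim r_i^2$. For any other factor, acting on an arc $J$, this norm is $O(|J|^{1+\eps})$. By (\ref{sums}) the sum of the norms is $\lesssim1$. The partial compositions are uniformly quasisymmetric, and we apply (\ref{three}) to them, with $y,z$ at a definite distance from $x$ and from each other. It shows first that the logarithms of their derivatives are uniformly bounded. The chain rule for $\chi$ and (\ref{three}) then bound these logarithms in $C^1$, and on a further application in $C^{1+\eps}$. This gives the first two claims. The power-law factors contribute non-positive terms to $\chi_F$, and the others contribute $o(1)$ in total. One of the arcs $f^i(W)$ has a critical point of $f$ as an endpoint, and the corresponding term is at most $-|x-y|^2/C$. This proves (\ref{Fbounds}).

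Put the origin at a minimum point of $v$, so that $F'(0)=1$. Consider any $C^2$ limit of such maps as $m\to0$ and $n\to\infty$. For the limit map, $H(x)=1/x-1/F(x)$ is non-negative, $H(0)=F''(0)/2$, and
$$H'(x)=x^{-2}(e^{\chi_F(0,x)}-1)\le-1/C.$$
Therefore $H\gtrsim1$ at all points at least $\varkappa$ to the left of the right end of $W'$. So $F''(0)\gtrsim1$ and $v(x)\gtrsim x^2$ in the limit. By compactness, if $m$ is universally small and $n$ is large, then $\kappa=v''(0)/2\asymp1$, and on $W$
$$v\asymp w,\qquad v=w\,(1+O(w^{\eps/2})),\qquad\text{where }w(x)=m+\kappa x^2.$$

Define $\vartheta\in(0,\pi)$ by $x=-\sqrt{m/\kappa}\cot\vartheta$, and put $\omega=\sqrt{m\kappa}$. Then $w=m/\sin^2\vartheta$ and $d\vartheta=\omega\,dx/w$. By Lemma~\ref{real}(a), $w\asymp w(x)$ on $[x,Fx]\cap W$. So each step of $F$ inside $W$ increases $\vartheta$ by an amount which is $\asymp\omega$ and equals $\omega(1+O(w^{\eps/2}))$. Within one step of the left end of $W$ we have $\vartheta\asymp\omega$, and within one step of the right end $\pi-\vartheta\asymp\omega$. It follows that $\sin\vartheta\asymp\omega\dep_n$, that is, $w\asymp\dep_n^{-2}$. This is the first assertion.

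Summing the steps again, we get $\vartheta=\omega(j+O(j^{1-\eps}))$ at depth $j$ in the left half of $W$, and the same formula for $\pi-\vartheta$ in the right half. At the middle this gives $\pi=\omega(L+O(L^{1-\eps}))$. Hence $\sin\vartheta=\sin(\pi j/L)(1+O(j^{-\eps}))$, and the second assertion follows.
\end{proof}

Put $u_n(x)=\log(|hI_n(x)|/|I_n(x)|)$.

\begin{cor}\label{qs}
At small scales $h$ is quasisymmetric with a universal constant. If $x,y$ lie in one $n$-bridge and have depth at least $j>1$, then $u_{n+1}(x)-u_{n+1}(y)=O(j^{-\eps})$.
\end{cor}

\begin{proof}
The second statement is immediate. For the first, let $\delta_{n+1}<d(x,y)\le\delta_n$. Cover $[x,y]$ by consecutive arcs $I_{n+1}(\cdot)$, starting from $x$. By Lemma~\ref{parab}, $|x-y|/s_n(x)$ is commensurable with a sum of inverse squares of depths, and thus with the corresponding ratio for $g$. The same holds for $s_{n+1}(x)/s_n(x)$. Now let $|x-y'|=|x-y|$, where $\delta_{n'+1}<d(x,y')\le\delta_{n'}$ and $n'\ge n$. Then $s_{n'}(x)\gtrsim s_{n+1}(x)$, so $n'-n\lesssim1$ by Lemma~\ref{real}(c). Hence $|hx-hy'|\asymp|hx-hy|$.
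\end{proof}

\section{An energy for the conjugacy}
\subsection{An explanation of the method}
This subsection is motivation only. Think of the divergent integral $\iint b_h\,d\cL$ as an energy of $h$. It is a relative entropy of two Liouville currents (cf.\ \cite{Bo}), and its quadratic part at the identity is the Weil--Petersson norm $H^{3/2}$ (cf.\ \cite{NV,TT}). The main observation is that replacing $h$ by $P_\ell\circ h\circ P_\ell^{-1}$ {\it increases} this energy, for every real $\ell>1$. The gain is comparable to the squared $H^{1/2}$ seminorm of $\log(h(x)/x)$.

On the other hand $h=g\circ h\circ f^{-1}$, so there can be no net gain. We cut the energy off at two levels, using almost invariant finite sets. The gain between the levels must then be paid for by terms located at the cut-offs. This gives an inequality of Caccioppoli type, which forces geometric decay.

\subsection{The truncated energy}
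A {\it grid} is a finite set $Z=\{z_i\}\subset\TT$, listed in cyclic order, whose gaps are small and whose adjacent gaps are commensurable. Put
$$N(Z)=\bigcup_i\,[z_i,z_{i+1}]\times[z_{i-1},z_{i+2}],\qquad d\tau_i=\Big(\frac1{x-z_{i-1}}+\frac1{z_{i+2}-x}\Big)dx.$$
The set $N(Z)$ is a symmetric neighborhood of the diagonal. For a symmetric function $\psi(x,y)$, continuous off the diagonal, define
\begin{multline*}
C_Z(\psi)=\sum_i\Big\{\int_{z_i}^{z_{i+1}}\big(\psi(x,z_{i-1})+\psi(x,z_{i+2})-\psi(z_{i-1},z_{i+2})\big)\,d\tau_i\\
-\psi(z_i,z_{i+1})+\psi(z_i,z_{i+2})\Big\}.
\end{multline*}
For two grids, define
$$\cE_{Z,Z'}(\psi)=\iint(1_{N(Z)}-1_{N(Z')})\,\psi\,d\cL+C_Z(\psi)-C_{Z'}(\psi).$$
The boundary terms are chosen to make the following identity exact.

\begin{lem}\label{null}
If $\psi(x,y)=p(x)+p(y)+\dfrac{v(x)-v(y)}{x-y}$, with $p,v$ continuous on $\TT$, then $\cE_{Z,Z'}(\psi)=0$.
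\end{lem}

\begin{proof}
Write $\psi(x,y)=\psi_0(x,y)+\psi_0(y,x)$, where $\psi_0(x,y)=p(x)-v(x)\xi$ and $\xi=1/(y-x)$. The double integral is twice that of $\psi_0$. For fixed $x$ we have $dy/(x-y)^2=-d\xi$, and $\psi_0$ is affine in $\xi$, so the trapezoid rule is exact. Thus the double integral equals
$$-\sum_i\int_{z_i}^{z_{i+1}}\big(\psi_0(x,z_{i-1})+\psi_0(x,z_{i+2})\big)\,d\tau_i$$
minus the same expression for $Z'$. These terms cancel those terms of $C_Z-C_{Z'}$ in which $x$ is the first argument of $\psi_0$.

In the remaining terms of $C_Z$ the first argument is a grid point. For $z=z_{i+2}$,
$$\int_{z_i}^{z_{i+1}}\big(\psi_0(z,x)-\psi_0(z,z_{i-1})\big)d\tau_i=v(z)\int_{z_i}^{z_{i+1}}\frac{dx}{(z-x)^2}=\psi_0(z,z_{i+1})-\psi_0(z,z_i).$$
The formula for $z=z_{i-1}$ is symmetric. So the integrals contribute
$$\sum_j\sum_\pm\big(\psi_0(z_j,z_{j\pm1})-\psi_0(z_j,z_{j\pm2})\big),$$
which cancels the terms outside the integrals.
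\end{proof}

\subsection{Changes of coordinates}
Let $k$ be a diffeomorphism, or the map $f_0$. Define $\cE^k$ and $C^k$ by
$$\cE_{kZ,kZ'}(\psi)=\cE^k_{Z,Z'}(\psi\circ(k\times k)),\qquad C_{kZ}(\psi)=C^k_Z(\psi\circ(k\times k)).$$
By (\ref{three}), they are obtained from $\cE$ and $C$ by the substitutions
\begin{equation}\label{pull}
d\cL\mapsto e^{\chi_k}d\cL,\qquad d\tau_i\mapsto e^{(\chi_k(x,z_{i-1})+\chi_k(x,z_{i+2})-\chi_k(z_{i-1},z_{i+2}))/2}d\tau_i.
\end{equation}

Call a function {\it negligible} if it is $O(|x-y|^\gamma(|x-y|+|Hx-Hy|))$ for some fixed circle homeomorphism $H$. Since $\int_\TT(H(x+t)-H(x))\,dx=t$, a negligible function $\psi$ satisfies
\begin{equation}\label{negl}
\iint_{|x-y|\le s}|\psi|\,d\cL+\sum_i\sup_{J_i\times J_i}|\psi|=O(s^\gamma)
\end{equation}
for any family of arcs $J_i$ of length at most $s$ with bounded overlap.

\begin{lem}\label{smooth}
Put $h_1=g_0\circ h\circ f_0^{-1}$. If the gaps of $Z$ and $Z'$ are at most $s$, then
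$$\cE_{\phi Z,\phi Z'}(b_h)=\cE_{Z,Z'}(b_{h_1})+O(s^\gamma).$$
\end{lem}

\begin{proof}
By (\ref{normal}), $h=\Phi\circ h_1\circ\phi^{-1}$. In particular $h_1^{\pm1}$ are H\"older with a universal exponent, and $b_{h_1}=O(\log(1/|x-y|))$. Up to a function $p(x)+p(y)$, which we may drop by Lemma~\ref{null},
$$b_h\circ(\phi\times\phi)=b_{h_1}-\tfrac12\chi_\Phi\circ(h_1\times h_1)+\tfrac12\chi_\phi.$$
The last two terms are negligible, and so is $|x-y|^{1+\eps}b_{h_1}$. Now use (\ref{pull}) and (\ref{negl}).
\end{proof}

\section{The key lemma: a power law increases the energy}\label{s:key}
In this section $\ell>1$, and $h$ is any increasing map of an interval $U$ centered at $0$ which fixes $0$ and is quasisymmetric with a universal constant. For $x,y\in U\setminus\{0\}$ put
$$a(x)=\log\frac{h(x)}x,\qquad r=\log\Big|\frac xy\Big|,\qquad R=\log\Big|\frac{h(x)}{h(y)}\Big|=r+a(x)-a(y).$$
Let $K(r)=\log|\sinh(r/2)|$ if $xy>0$, and $K(r)=\log\cosh(r/2)$ if $xy<0$. Then $K''=-\sigma_1$ or $K''=\tl\sigma_1$, respectively. Put
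$$B_\ell(x,y)=K(\ell R)-K(\ell r)-\ell K'(\ell r)(R-r).$$
We have $\log|x-y|=\log2+\frac12\log|xy|+K(r)$ and $K'(r)=(x+y)/(2(x-y))$. Therefore
\begin{equation}\label{breg}
B_\ell(x,y)=b_{P_\ell hP_\ell^{-1}}(P_\ell x,P_\ell y)-\frac{\ell a(x)P_\ell(x)-\ell a(y)P_\ell(y)}{P_\ell(x)-P_\ell(y)},
\end{equation}
and the same holds for $\ell=1$. The {\it gain} is the function $D=e^{\chi_{P_\ell}}B_\ell-B_1$. By Taylor's formula,
\begin{equation}\label{gain}
D\,d\cL=\Big(\int_r^R(R-u)\,\kappa(r,u)\,du\Big)dt\,dr\qquad(xy>0),
\end{equation}
and the same holds with $\tl\kappa$ in place of $\kappa$ for $xy<0$, where
$$\kappa(r,u)=\sigma_1(r)\sigma_1(u)-\sigma_\ell(r)\sigma_\ell(u),\qquad\tl\kappa(r,u)=\tl\sigma_\ell(r)\tl\sigma_\ell(u)-\tl\sigma_1(r)\tl\sigma_1(u).$$
The kernel $\kappa$ is positive, but $\tl\kappa$ changes sign. We have to show that its negative part is dominated.

Call a pair $(x,y)$ {\it close} if $xy>0$ and $|r|\le1$. With $\Lambda(t)=t-1-\log t$, put
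$$G(x,y)=(R-r)^2+1_{\rm close}\cdot r^2\Lambda(R/r),\qquad d\mm=G\,d\cL,\qquad S(s)=[-s,s]^2.$$

\begin{lem}\label{elem}
{\rm(a)} $|D|\lesssim G$ everywhere. On close pairs, $D\asymp G$ and $|B_\ell-B_1|+r^2|B_1|\lesssim G$.

{\rm(b)} If $|x-y|\gtrsim\max(|x|,|y|)$, then $|B_1|+|B_\ell|\lesssim(R-r)^2$.

{\rm(c)} For $0<\eta\le2$, the pairs in $S(s)\setminus S(s/2)$ with $|x-y|\le\eta s$ have $\mm$-measure $\lesssim\eta^\gamma$.
\end{lem}

\begin{proof}
We may assume $r\ge0$. Quasisymmetry gives $|R|\lesssim1+r$. For $xy>0$ it also gives $r^{1/\gamma}\lesssim R\lesssim r^\gamma$ when $r\le1$, and $R\gtrsim1$ when $r\gtrsim1$. This proves (b), since $K''$ is bounded on the relevant range.

The function $\sigma_1-\sigma_\ell$ is positive and bounded, and tends to $(\ell^2-1)/12$ at $0$. As
\begin{equation}\label{split}
\kappa(r,u)=(\sigma_1-\sigma_\ell)(r)\,\sigma_1(u)+\sigma_\ell(r)\,(\sigma_1-\sigma_\ell)(u),
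\end{equation}
we have $\kappa\asymp r^{-2}+u^{-2}$ for bounded $r,u>0$. Also $\sigma_1(u)\le u^{-2}$ and $\int_r^R(R-u)u^{-2}du=\Lambda(R/r)$. This proves (a) for close pairs. For the other pairs it follows from (b), because $e^{\chi_{P_\ell}}\le\ell^2$.

In (c), the variable $t$ ranges over a bounded interval. The pairs which are not close contribute $\lesssim\int(1+r)^2e^{-r}dr$, and they occur only if $\eta\gtrsim1$. For close pairs, $G/r^2\lesssim1+\log(1/r)+r^{\gamma-2}R$. Since $h$ is monotone, $\int R\,dt\lesssim r$. It remains to integrate over $r\lesssim\eta$.
\end{proof}

\begin{lem}[\bf Key lemma]\label{key}
There is a set of pairs $\cY$ such that, for $0<s'<s$ with $[-s,s]\subset U$,
\begin{gather}
\iint_{S(s)\setminus S(s')}D\,d\cL\ge C^{-1}\mm\big(\cY\cap S(s)\setminus S(s')\big)-C\,\mm\big(S(s')\setminus S(s'/C)\big),\label{key1}\\
\mm(S(s))\le C\,\mm(\cY\cap S(s)).\label{key2}
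\end{gather}
\end{lem}

\begin{proof}
By symmetry we consider only pairs with $r>0$. For $\mathbf v=(r,u)$ put $\langle R\rangle_{\mathbf v}=(R-u)_+$ if $u>r$, and $\langle R\rangle_{\mathbf v}=(u-R)_+$ if $u<r$. The inner integral in (\ref{gain}) is $\int\kappa(\mathbf v)\langle R\rangle_{\mathbf v}\,du$. Define
$$M(\mathbf v)=\sum_\pm\int_{\log s'}^{\log s}\big\langle R(\pm e^t,\pm e^{t-r})\big\rangle_{\mathbf v}dt,\qquad\tl M(\mathbf v)=\sum_\pm\int_{\log s'}^{\log s}\big\langle R(\pm e^t,\mp e^{t-r})\big\rangle_{\mathbf v}dt.$$
Since $h$ is monotone, $M=0$ for $u\le0$, and we read $\kappa M$ as $0$ there. Then
$$\frac12\iint_{S(s)\setminus S(s')}D\,d\cL=\int_{r>0}(\kappa M+\tl\kappa\tl M)\,d\mathbf v.$$
We estimate this integral on each ray $\mathbf v=\tau\mathbf w$, where $|\mathbf w|=1$ and the measure is $\tau\,d\tau$. On a fixed ray we write $\kappa(\tau)$ for $\kappa(\tau\mathbf w)$, and so on. The positive and negative parts of $\tl\kappa$ are $\tl\kappa_\pm$.

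\smallskip
{\it Step 1: the mass of $\tl\kappa$.} The ratio $\tl\sigma_\ell(r)/\tl\sigma_1(r)$ decreases from $\ell^2$ to $0$ as $|r|$ grows. So there is $\tau_0\lesssim1$ such that $\tl\kappa>0$ for $\tau<\tau_0$, and $\tl\kappa<0$ for $\tau>\tau_0$. Put $m_\pm=\int\tau\tl\kappa_\pm\,d\tau$ and $m_0=\int\tau\,\tl\sigma_1(r)\tl\sigma_1(u)\,d\tau$. Rescaling $\tau$ shows that $m_+-m_-=(\ell^2-1)m_0$. Since $m_-\le m_0$,
\begin{equation}\label{mass}
m_-\le\ell^{-2}m_+.
\end{equation}

\smallskip
{\it Step 2: comparison of the kernels.} Suppose that $u>0$ on the ray. We claim that
\begin{equation}\label{compare}
\tau_1\tl\kappa_-(\tau_1)\le\min(1,r/2)\,\tau\kappa(\tau)\qquad\text{for }\tau_1\ge\tau,\quad\text{where }(r,u)=\tau\mathbf w.
\end{equation}
The ratio $\tl\sigma_\ell(r)/\sigma_\ell(r)=\tanh^2(\ell r/2)$ increases with $\ell$. Hence $\tl\sigma_\ell/\tl\sigma_1\ge\sigma_\ell/\sigma_1$, and
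$$-\tl\kappa(r,u)\le\tanh^2(r/2)\tanh^2(u/2)\,\kappa(r,u)\le\min(1,r/2)\,\kappa(r,u).$$
Thus (\ref{compare}) follows if $\tau^2\kappa(\tau)$ is decreasing. The function $r^2\sigma_\ell(r)$ is decreasing for every $\ell$, so by (\ref{split}) it suffices that $\sigma_1-\sigma_\ell$ be decreasing. With $y=\ell r/2$,
$$-\frac{\partial\sigma_\ell(r)}{\partial\ell}=\frac\ell2\cdot\frac{y\cosh y-\sinh y}{\sinh^3y}.$$
The numerator and the denominator vanish at $0$, and the quotient of their derivatives is the decreasing function $2y/(3\sinh2y)$. So the fraction is decreasing, as required.

\smallskip
{\it Step 3: a triangle inequality.} Choose $\tau'\in(0,\tau_0)$ with $m_+\tl M(\tau')\le\int\tau\tl\kappa_+\tl M\,d\tau$, and let $r'$ be the first coordinate of $\tau'\mathbf w$. We have
$$R(\pm e^t,\mp e^{t-r'-r})=R(\pm e^t,\mp e^{t-r'})+R(\mp e^{t-r'},\mp e^{t-r'-r}),$$
and $\langle R+R'\rangle_{\mathbf v+\mathbf v'}\le\langle R\rangle_{\mathbf v}+\langle R'\rangle_{\mathbf v'}$ for $\mathbf v,\mathbf v'$ on one ray. Since $0<r'\lesssim1$, it follows that
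$$\tl M(\tau'+\tau)\le\tl M(\tau')+M(\tau)+M^\partial(\tau),$$
where $M^\partial$ is defined like $M$, with $t$ running over $[\log(s'/C),\log s']$. On rays with $u\le0$ the last two terms vanish. Now (\ref{mass}) and (\ref{compare}) give
$$\int\tau\tl\kappa_-\tl M\,d\tau\le\ell^{-2}\int\tau\tl\kappa_+\tl M\,d\tau+\int\min(1,r/2)\,\tau\kappa\,(M+M^\partial)\,d\tau.$$
Integrating over the rays, we obtain
$$\int(\kappa M+\tl\kappa\tl M)\,d\mathbf v\ge(1-\ell^{-2})\int\tl\kappa_+\tl M\,d\mathbf v+\frac12\int_{r\le1}\kappa M\,d\mathbf v-\int\kappa M^\partial\,d\mathbf v.$$

Choose a universal $r_0\in(0,1]$ such that $\tl\kappa\gtrsim1$ on $[-2r_0,2r_0]^2$. Let $\cY$ consist of the close pairs and of the pairs with $xy<0$, $|r|\le r_0$. For the latter $|R|\lesssim1$, so $\int\tl\kappa_+\langle R\rangle_{\mathbf v}du\gtrsim(R-r)^2$. Together with Lemma~\ref{elem}(a), this proves (\ref{key1}).

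\smallskip
{\it Step 4: the remaining pairs.} Put
$$V(r)=\sum_\pm\int_{-\infty}^{\log s}\big(a(\pm e^t)-a(\pm e^{t-r})\big)^2dt,$$
and define $\tl V$ in the same way with opposite signs. By Minkowski's inequality, $V(r)\le k^2V(r/k)$ for integers $k\ge1$, and $\tl V(r'+r)\le2\tl V(r')+2V(r)$. The first inequality gives $\int_0^\infty Ve^{-r}dr\lesssim\int_0^1V\,dr$. The second, averaged over $r'\in(0,r_0)$, gives $\int_{r_0}^\infty\tl Ve^{-r}dr\lesssim\int_0^{r_0}\tl V\,dr+\int_0^1V\,dr$. Outside $\cY$ we have $G=(a(x)-a(y))^2$ and $d\cL\lesssim e^{-r}dt\,dr$. This proves (\ref{key2}).
\end{proof}

We will also need to bound $G$ on measures which are singular with respect to $\cL$.

\begin{lem}\label{trace}
Fix $0<\beta\le1/2$. Let $J\subset U$ be an interval, and let $\pi$ be a measure on the pairs in $J\times J$ with $|x-y|\asymp|J|$. Suppose that both marginals of $\pi$ give every interval $Q\subset J$ mass $\lesssim(|Q|/|J|)^{2\beta}$. Then, with a constant depending on $\beta$,
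$$\int(R-r)^2\,d\pi\lesssim\iint_{J\times J}\Big(\frac{|x-y|}{|J|}\Big)^\beta d\mm.$$
If $\dist(J,0)\ge|J|$, the same bound holds for $\int G\,d\pi$.
\end{lem}

\begin{proof}
Let $Q_k(x)$ be the dyadic subinterval of $J$ of generation $k$ which contains $x$. Let $a_Q$ be the mean of $a$ over $Q$, and put $O_Q=|Q|^{-2}\iint_{Q\times Q}(a(x)-a(y))^2dx\,dy$. Telescoping and the Cauchy--Schwarz inequality give $(a(x)-a_J)^2\lesssim\sum_k2^{\beta k}O_{Q_k(x)}$. Hence
$$\int(a(x)-a(y))^2d\pi\lesssim\sum_Q\Big(\frac{|Q|}{|J|}\Big)^\beta O_Q\lesssim\iint_{J\times J}(a(x)-a(y))^2\Big(\frac{|x-y|}{|J|}\Big)^\beta d\cL.$$

Now let $\dist(J,0)\ge|J|$. By quasisymmetry, the values of $R/r$ at all pairs in $J\times J$ with $|x-y|\asymp|J|$ are commensurable with one number $\theta$. The same is true of $|r|$. If $\theta\ge1/C$, then $r^2\Lambda(R/r)\lesssim(R-r)^2$ for these pairs, and we are done. If $\theta<1/C$ with $C$ large, then $\Lambda(R/r)\asymp\log(1/\theta)$ for all of them. In that case each value of $r^2\Lambda(R/r)$ is commensurable with its $\cL$-integral over the pairs with $|x-y|\ge|J|/2$.
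\end{proof}

\section{Rigidity at the critical points}
\subsection{Removing the linear part}
For $c\in\Crit(f)$ choose a small interval $U_c$ centered at $c$. We require that $f_0$ be a pure power on $2U_c$, that $g_0$ be a pure power on $h(2U_c)$, and that Corollary~\ref{qs} apply on $2U_c$. When working in $2U_c$ we place $c$ and $h(c)$ at the origin, and use the notation of \S\ref{s:key}. We regard $\mm$ as a single measure on $\bigcup_cU_c\times U_c$.

Let $\zeta$ be a smooth function which equals $1$ on each $U_c$ and is supported in the interiors of the $2U_c$. Put
$$v(x)=\zeta(x)\,x\,a(x),\qquad p=\tfrac12\big(\log g_0'\circ h-\log f_0'-vf_0''/f_0'\big).$$
These functions are continuous on $\TT$, and $p=0$ on each $U_c$. Define
\begin{align*}
\psi(x,y)&=b_h(x,y)-\frac{v(x)-v(y)}{x-y},\\
\tl\psi(x,y)&=b_{h_1}(f_0x,f_0y)-\frac{f_0'(x)v(x)-f_0'(y)v(y)}{f_0(x)-f_0(y)}-p(x)-p(y).
\end{align*}
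By (\ref{breg}), $\psi=B_1$ and $\tl\psi=B_\ell$ on $U_c\times U_c$. In general, the chain rule gives
$$\tl\psi-\psi=-\tfrac12\big(\chi_{g_0}(hx,hy)-\chi_{f_0}-v(x)\partial_x\chi_{f_0}-v(y)\partial_y\chi_{f_0}\big).$$
At a definite distance from the critical points, $\chi_{f_0}$ and $\chi_{g_0}$ are smooth multiples of $(x-y)^2$, and $v(x)-v(y)=O(|x-y|+|hx-hy|)$. Therefore
\begin{equation}\label{outer}
\tl\psi-\psi\ \text{ and }\ (x-y)^2\psi\ \text{ are negligible away from }\Crit(f).
\end{equation}

\subsection{The balance of energy}
Fix $c_0\in\Crit(f)$. For large $m$ and a point $z\in I_m(c_0)$, to be chosen below, put
$$Z_m=\{f^j(z):0<j\le q_{m+1}\},\qquad Z_m^-=f^{-1}(Z_m).$$
By Lemma~\ref{real} these are grids with gaps $O(\lambda^m)$. The second is obtained from the first by moving the single point $f^{q_{m+1}}(z)$ to $z$, without changing the cyclic order. We label them accordingly. The set $N_m=N(Z_m)$ lies between $\{d(x,y)\le\delta_m\}$ and $\{d(x,y)\le4\delta_m\}$, and so does $N(Z_m^-)$.

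Let $n\ge m+4$, so that $N_n\subset N_m$. Since $Z_m=\phi(f_0Z_m^-)$, Lemmas~\ref{null} and~\ref{smooth} give
$$\cE_{Z_m,Z_n}(\psi)=\cE_{Z_m,Z_n}(b_h)=\cE_{f_0Z_m^-,f_0Z_n^-}(b_{h_1})+O(\lambda^m)=\cE^{f_0}_{Z_m^-,Z_n^-}(\tl\psi)+O(\lambda^m).$$
Define the {\it flux} at level $m$ by
$$\Fl_m=C^{f_0}_{Z_m^-}(\tl\psi)-C_{Z_m}(\psi)+\iint(1_{N(Z_m^-)}-1_{N_m})\,\tl\psi\,e^{\chi_{f_0}}d\cL.$$
Using (\ref{outer}) and (\ref{negl}) outside the squares $U_c\times U_c$, we arrive at
\begin{equation}\label{balance}
\sum_c\iint_{(U_c\times U_c)\cap N_m\setminus N_n}D\,d\cL=\Fl_n-\Fl_m+O(\lambda^m),
\end{equation}
uniformly in $n$ and in the base points of the grids.

\begin{lem}\label{flux}
There is a universal $\beta>0$ such that for every large $m$ the point $z$ can be chosen so that
$$|\Fl_m|\lesssim\Theta_m+O(\lambda^m),\qquad\text{where}\quad\Theta_m=\iint_{d(x,y)\le16\delta_m}\Big(\frac{|x-y|}{s_m(x)}\Big)^\beta d\mm.$$
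\end{lem}

\begin{proof}
We choose $z$ uniformly at random in $I_m(c_0)$, and bound the expectation of $|\Fl_m|$. The $i$-th point of $Z_m$ is $f^{j(i)}(z)$, with $j(i)$ independent of $z$. Let $J_i$ be the arc of $d$-radius $8\delta_m$ about $f^{j(i)}(c_0)$. These arcs have bounded overlap, and $s_m\asymp|J_i|$ on $J_i$.

The $i$-th terms of $C_{Z_m}$ and $C^{f_0}_{Z_m^-}$ involve only pairs in $J_i\times J_i$ with $|x-y|\asymp|J_i|$. The measure $\tau_i$ and its pull-back by $f_0$ have densities $\lesssim1/|J_i|$ on $[z_i,z_{i+1}]$. By Lemma~\ref{real}(b), a given grid point in $J_i$ falls in an interval $Q$ with probability $\lesssim(|Q|/|J_i|)^{2\beta}$, for some universal $\beta\le1/2$. Consequently, the total variation measures of these two terms, averaged over $z$, satisfy the hypothesis of Lemma~\ref{trace}. Let $\pi_i$ be their sum. There are three cases.

(i) The arc $J_i$ is not contained in any $U_c$. The two grids agree on $J_i$. By (\ref{pull}), (\ref{outer}) and (\ref{negl}), all such $i$ together contribute $O(\lambda^m)$.

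(ii) We have $J_i\subset U_c$ and $\dist(J_i,c)\ge|J_i|$, and the $i$-th terms do not involve the moved point. All the pairs involved are close, and their values of $|r|$ are commensurable. By (\ref{pull}), the density of $\tau_i$ changes by a factor which is within $Cr^2$ of $1$. So the expected absolute difference of the two terms is
$$\lesssim\int(|B_\ell-B_1|+r^2|B_1|)\,d\pi_i\lesssim\int G\,d\pi_i.$$

(iii) In the remaining case $J_i\subset U_c$ and $\dist(J_i,c)\lesssim|J_i|$, because the moved point is within $d$-distance $2\delta_m$ of $c_0$. By Lemma~\ref{elem}(b), the expected absolute value of each of the two terms is $\lesssim\int(R-r)^2d\pi_i$.

By Lemma~\ref{trace} and bounded overlap, cases (ii) and (iii) together contribute $\lesssim\Theta_m$. Finally, the pairs in the symmetric difference of $N_m$ and $N(Z_m^-)$ lie within $Cs_m(c_0)$ of $c_0$ and satisfy $|x-y|\asymp s_m(c_0)$. By Lemma~\ref{elem}(b), the last term of $\Fl_m$ is $\lesssim\Theta_m$ as well.
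\end{proof}

\subsection{Proof of Theorem~\ref{local}}
Choose the grids as in Lemma~\ref{flux}. At each critical point $c$, let $S_m=S(s_m^*)$ be the largest square centered at $(c,c)$ on which $d(x,y)\le\delta_m$. By Lemma~\ref{real}(a),(d), $s_m^*\asymp s_m(c)$. Inside $U_c\times U_c$, the integral in (\ref{balance}) is
$$\iint_{S_m\setminus S_n}D\,d\cL+\iint_{N_m\setminus S_m}D\,d\cL-\iint_{N_n\setminus S_n}D\,d\cL.$$
The three integrals converge absolutely by Lemma~\ref{elem}.

A pair in $N_m\setminus S_m$ which is not close satisfies $|x-y|\gtrsim\max(|x|,|y|)\gtrsim s_m(c)$. Then $|x-y|\gtrsim s_m(x)$ by Lemma~\ref{real}(e), so these pairs have $\mm$-measure $\lesssim\Theta_m$. On close pairs $D\asymp G$. Hence the second integral is at least $C^{-1}\mm(N_m\setminus S_m)-C\Theta_m$. We bound the first integral from below by (\ref{key1}), and the third from above by Lemma~\ref{elem}(a). Now let $n\to\infty$ and use (\ref{key2}). Writing $A_m=\mm\{d(x,y)\le\delta_m\}$, we obtain
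\begin{equation}\label{pre}
A_m\lesssim\Theta_m+O(\lambda^m)+\liminf_{n\to\infty}X_n,\qquad X_n=\Theta_n+\sum_c\mm\big((U_c\times U_c)\cap N_n\setminus S(s_n^*/C)\big).
\end{equation}

We claim that $\Theta_n\lesssim X_n\lesssim1$. Split $U_c\times U_c$ into dyadic shells $S(s)\setminus S(s/2)$. For $s\ge s_n^*/C$, the relevant pairs of the shell satisfy $|x-y|\lesssim s\,(s_n(c)/s)^\gamma$, by Lemma~\ref{real}(e). By Lemma~\ref{elem}(c), their measure is bounded by a positive power of $s_n(c)/s$. The smaller shells enter only $\Theta_n$, each with measure $\lesssim1$ and weight $\lesssim(s/s_n(c))^\beta$. Both series are geometric, which proves the claim.

Thus $A_m$ is finite for large $m$. The sets $\{d(x,y)\le\delta_m\}$ decrease to the diagonal, so $A_m\to0$. Since $X_n\lesssim A_{n-8}$, the lower limit in (\ref{pre}) vanishes, and
\begin{equation}\label{cacc}
A_m\lesssim\Theta_m+O(\lambda^m).
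\end{equation}

Fix a pair $(x,y)$. By Lemma~\ref{real}(a),(c), the sum of $(|x-y|/s_k(x))^\beta$ over all $k\ge m$ with $d(x,y)\le16\delta_k$ is $\lesssim1$. Hence $\sum_{k\ge m}\Theta_k\lesssim A_{m-8}$. Sum (\ref{cacc}) over the levels $k\ge m$. As $A_k$ is decreasing, for every integer $L\ge1$
$$LA_{m+L}\le\sum_{k\ge m}A_k\le CA_{m-8}+O(\lambda^m).$$
Taking $L\ge2C$, we conclude that $A_m=O(\lambda^m)$, with a new universal $\lambda$.

By Lemma~\ref{real}(d), $s_m(c)$ decays at most at a universal geometric rate. So $\mm(S(s))=O(s^{3\alpha})$ for a universal $\alpha\in(0,1)$, and therefore
$$\frac1{s^2}\iint_{S(s)}(a(x)-a(y))^2\,dx\,dy=O(s^{3\alpha}).$$
Comparing dyadic values of $s$, we see that the means of $a$ over $[-s,s]$ converge to a number $a_0$, and that $s^{-1}\int_{-s}^s(a-a_0)^2dx=O(s^{3\alpha})$. Suppose that $|a(x)-a_0|\ge\eta$, where $\eta\le1$. Since $h$ is monotone, $|a-a_0|\ge\eta/2$ on an interval of length $\gtrsim\eta|x|$ inside $[-2|x|,2|x|]$. Hence $\eta^3=O(|x|^{3\alpha})$. Thus $a(x)=a_0+O(|x|^\alpha)$, which is the assertion of the theorem. \qed

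\section{Rigidity on the whole circle}
The passage from the critical point to the whole circle was made in \cite{dFdM1,KT} for one critical point, and in \cite{EG,E} for two. We give a direct argument for any number.

\begin{lem}\label{moeb}
On every $n$-arc $T$, the M\"obius map $M$ which agrees with $h$ at the ends and at the midpoint of $T$ satisfies $|h-M|=O(\lambda^n)|hT|$.
\end{lem}

\begin{proof}
For a quadruple $Q$, let $[Q]$ be the change of $\log\Cr(Q)$ under $h$. Then $[fQ]-[Q]$ is a signed sum of four values of $\frac12(\chi_f(x,y)-\chi_g(hx,hy))$. Let $Q$ lie in an $n$-arc $T'$, and let $j\le q_{n+1}$. We claim that
\begin{equation}\label{transport}
[f^jQ]-[Q]=O(\lambda^n).
\end{equation}
By continuity we may assume that the orbit of $Q$ avoids $\Crit(f)$. The maps $\phi$ and $\Phi$, and the maps $f_0$ and $g_0$ away from their critical points, contribute $O(\lambda^n)$ in total.

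Consider the images of $T'$ in $U_c$, and put $s=s_{\lfloor n/2\rfloor}(c)$. Those at distance at least $s$ from $c$ contribute $O(\lambda^n)$, by the last estimate of (\ref{sums}) for $f$ and for $g$. For the others, $R-r=O(s^\alpha)$ by Theorem~\ref{local}. The derivative of $\chi_{P_\ell}$ with respect to $r$ is $\lesssim\min(1,|r|)$ in absolute value, for either sign of $xy$. So the first estimate of (\ref{sums}) bounds their contribution by $O(ns^\alpha)$. This proves (\ref{transport}).

Choose $j<q_{n+1}$ such that $T'=f^{-j}(T)$ is within $d$-distance $2\delta_n$ of $c_0$. On $T'$ the map $h$ is affine up to $O(\lambda^n)|hT'|$. Let $Q\subset T$ have gaps at least $\eta|T|$. The gaps of $f^{-j}Q$ are $\gtrsim\eta^C|T'|$, so $[Q]=O(\lambda^n\eta^{-C})$ as long as this quantity is small. Take $\eta=\lambda^{n/(2C)}$, and let $Q$ consist of the three interpolation points and a point $x$. This gives the estimate when $x$ is at distance at least $\eta|T|$ from them. For the other $x$ it follows by monotonicity, since $M$ has bounded distortion by Corollary~\ref{qs}.
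\end{proof}

Let $T_n(x)$ be the arc of $d$-radius $2\delta_n$ about $x$.

\begin{lem}\label{affine}
On $T=T_n(x)$, the map $h$ is affine up to an error $O(\lambda^n)|hT|$.
\end{lem}

\begin{proof}
Let $M_k$ be the M\"obius map of Lemma~\ref{moeb} on $T_k=T_k(x)$, and put $\nu_k=|T_k|\max_{T_k}|M_k''/M_k'|\lesssim1$. The function $M_k''/M_k'$ has constant sign and commensurable values on $T_k$, and $b_{M_k}(y,z)$ is the mean of $\log M_k'(y)$ and $\log M_k'(z)$. Put $\Delta_n=|u_n(x)-u_n(f^{-q_n}x)|$. For $k\le n$ and $\theta=s_n(x)/s_k(x)$, Lemma~\ref{moeb} gives
\begin{equation}\label{nu}
\Delta_n\lesssim\theta\nu_k+O(\lambda^k/\theta),\qquad\nu_n\lesssim\Delta_n+O(\lambda^n),
\end{equation}
provided that $\lambda^k/\theta$ is small. It suffices to show that $\Delta_n$ is exponentially small.

Let $\eta=\lambda_1^n$, with a universal $\lambda_1$ sufficiently close to $1$. Let $k<n$ be maximal with $s_n(x)\le\eta s_k(x)$. By Lemma~\ref{real}(c), $k\ge n/2$. By maximality, $s_n(x)>\eta s_{k+1}(x)$.

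If $s_{k+1}(x)\ge\eta s_k(x)$, then $\eta^2\le\theta\le\eta$, and (\ref{nu}) gives $\Delta_n=O(\eta+\lambda^{n/2}\eta^{-2})$.

Otherwise $\dep_k(x)\gtrsim\eta^{-1/2}$ by Lemma~\ref{parab}, so $\Delta_{k+1}=O(\eta^{\eps/2})$ by Corollary~\ref{qs}. Then $\nu_{k+1}=O(\eta^{\eps/2}+\lambda^{n/2})$. Applying (\ref{nu}) to the levels $k+1$ and $n$, we get $\Delta_n=O(\eta^{\eps/2}+\lambda^{n/2}\eta^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Let $d(x,y)\le\delta_n$. Lemmas~\ref{affine} and~\ref{parab} give
$$u_n(y)=u_n(x)+O(\lambda^n),\qquad u_{n+1}(y)=u_n(x)+O(\lambda^{n/2})\quad\text{if }\dep_n(y)\le\lambda^{-n/4}.$$
If $x$ has depth greater than $\lambda^{-n/4}$, choose $y$ of depth exactly $\lambda^{-n/4}$ between $x$ and the nearer end of its bridge. Then $u_{n+1}(x)-u_{n+1}(y)=O(\lambda^{\eps n/4})$ by Corollary~\ref{qs}. So in all cases $u_{n+1}(x)-u_n(x)=O(\lambda^n)$, with a new $\lambda$.

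Hence the continuous functions $u_n$ converge uniformly to a function $u$, whose oscillation on each $I_n(x)$ is $O(\lambda^n)$. Tiling an arbitrary arc by consecutive arcs $I_n(\cdot)$ and letting $n\to\infty$, we find that $h(y)-h(x)=\int_x^ye^u$. Thus $h$ is a $C^1$ diffeomorphism, and $\log h'=u$.

Since $\dep_n\le\delta_n/\delta_{n+1}$, Lemma~\ref{parab} gives $1/s_n(x)=O(C^n\delta_n^{-2})=O(C^nq_{n+1}^2)$. Under (\ref{arith}) this grows at most exponentially. If $\delta_{n+1}<d(x,y)\le\delta_n$, then $|x-y|\gtrsim s_{n+1}(x)$, while $u(x)-u(y)=O(\lambda^n)$. So $u$ is H\"older continuous.
\end{proof}

Theorems~\ref{local} and~\ref{global} together give the Main Theorem.

\begin{proof}[Proof of Corollary~\ref{ren}]
The $n$-th renormalization at $c$ is the pair of maps $f^{q_{n+1}}$, $f^{q_n}$, rescaled so that $I_n(c)$ has unit length. These maps are uniformly Lipschitz by Lemma~\ref{real}(b). The rescaled map $h$ conjugates them to the corresponding maps for $g$, and by Theorem~\ref{local} it is $O(\lambda^n)$-close to the identity.
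\end{proof}

\section{Sharpness of the arithmetic condition}
We prove Theorem~\ref{sharp} by successive conjugations, in the manner of Anosov and Katok \cite{AK}. Let $n$ run through a sequence along which $\frac1n\log q_{n+1}\to\infty$, and put
$$q=q_{n+1},\qquad\eta=\exp\big(-\sqrt{n\log q}\,\big).$$
Then $\eta A^n\to0$ for every $A>0$, while $\eta q^{\theta}\to\infty$ for every $\theta>0$.

The map $f^{q+1}$ has boundedly many critical points in $I_n(c_0)$. So there is a closed arc $J$ in the interior of $I_n(c_0)$ whose length, and whose distance from $\Crit(f^{q+1})$, are $\asymp s_n(c_0)$. The arcs $J_i=f^i(J)$ with $0\le i\le q$ avoid $\Crit(f)$. They are pairwise disjoint, except possibly for $J_0$ and $J_q$. The argument which proved (\ref{Fbounds}) now works in every $C^r$. It shows that the maps $f^i:J\to J_i$, rescaled to unit intervals, are bounded in each $C^r$ together with their inverses, uniformly in $i$ and $n$.

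Fix a smooth function $\xi$ supported in $(0,1)$, with $\xi(1/2)=0$ and $\xi'(1/2)=1$. Let $k_0$ be the diffeomorphism supported in $J$ which equals $t+\eta\xi(t)$ in the rescaled coordinate. Put $k_i=f^i\circ k_0\circ f^{-i}$ and $H=k_1\circ\dots\circ k_q$. Then $H$ is a $C^\infty$ diffeomorphism which is $O(\eta)$-close to the identity in $C^1$, and
$$H\circ f\circ H^{-1}=f\circ\Psi,\qquad\Psi=k_0\circ k_q^{-1}.$$
Both $J_0$ and $J_q$ have length $\asymp s_n(c_0)$, and $1/s_n(c_0)=O(C^n)$. So the $C^r$ distance from $\Psi$ to the identity is $O(\eta C^{rn})$, which tends to $0$ for every $r$. On the other hand, one of the arcs $J_1,\dots,J_q$ has length at most $1/q$. On this arc $H'$ takes the value $1$, and also the value $1+\eta$, which is the multiplier of a fixed point.

Take levels $n_1<n_2<\cdots$ from our sequence. Denote the corresponding objects by $H_j,\Psi_j,\eta_j$, and put $\mathsf h_j=H_1\circ\dots\circ H_j$. Then
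$$\mathsf h_j\circ f\circ\mathsf h_j^{-1}=(\mathsf h_{j-1}\circ f\circ\mathsf h_{j-1}^{-1})\circ(\mathsf h_{j-1}\circ\Psi_j\circ\mathsf h_{j-1}^{-1}).$$
If the levels grow fast enough, then $\mathsf h_j$ converges in $C^1$ to a diffeomorphism $h$, and $g=h\circ f\circ h^{-1}$ equals $f$ precomposed with a $C^\infty$ diffeomorphism. This diffeomorphism and $h$ both fix $\Crit(f)$, so $g$ is of class $C^\infty$ with the same exponents.

For fixed $\mathsf h_{j-1}$, the oscillation of $\log\mathsf h_{j-1}'$ on the short arc of step $j$ is $O(1/q_{n_j+1})=o(\eta_j)$. The later factors can be taken as close to the identity in $C^1$ as we wish. So we can arrange that $\log h'$ oscillates by at least $\eta_j/2$ on an arc of length at most $1/q_{n_j+1}$, for every $j$. Since $\eta_jq_{n_j+1}^\theta\to\infty$ for all $\theta>0$, the derivative $h'$ is not H\"older continuous. \qed

\section{Concluding remarks}
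The dynamics enters the proof of Theorem~\ref{local} only through the real bounds, the quasisymmetry of $h$, and the existence of grids which are invariant up to one point. Almost parabolic returns cause no trouble there, because the flux is estimated by the same measure $\mm$ as the gain. Three natural problems are not addressed by our argument.

Corollary~\ref{ren} gives contraction inside each topological class for every real exponent. We have not constructed an analytic renormalization operator, as was done in \cite{Ya} for cubic maps and in \cite{GY1} for exponents near odd integers.

\medskip
\noindent{\bf Question.} {\sl Is the renormalization horseshoe uniformly hyperbolic, in a suitable Banach manifold, for every $\ell>1$?}

\medskip
The proof of the Key Lemma uses the symmetry of $P_\ell$. Different coefficients on the two sides of the critical point would shift one of the two terms of $\tl\kappa$.

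\medskip
\noindent{\bf Question.} {\sl For which asymmetric power laws does the Main Theorem remain true?}

\medskip
Finally, the examples of Theorem~\ref{sharp} are obtained with bump functions, while the analytic examples of \cite{Av} have specially chosen rotation numbers.

\medskip
\noindent{\bf Question.} {\sl Is (\ref{arith}) also necessary for global $C^{1+\alpha}$ rigidity in the analytic class?}

\begin{thebibliography}{GMdM}
\bibitem[AK]{AK} D. Anosov, A. Katok, {\it New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970), 1--35.
\bibitem[Av]{Av} A. Avila, {\it On rigidity of critical circle maps}, Bull. Braz. Math. Soc. 44 (2013), 611--619.
\bibitem[Bo]{Bo} F. Bonahon, {\it The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988), 139--162.
\bibitem[dFdM1]{dFdM1} E. de Faria, W. de Melo, {\it Rigidity of critical circle mappings I}, J. Eur. Math. Soc. 1 (1999), 339--392.
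\bibitem[dFdM2]{dFdM2} E. de Faria, W. de Melo, {\it Rigidity of critical circle mappings II}, J. Amer. Math. Soc. 13 (2000), 343--370.
\bibitem[E]{E} G. Estevez, {\it $C^1$ robust rigidity for bi-critical circle maps}, arXiv:2501.06329.
\bibitem[EdF]{EdF} G. Estevez, E. de Faria, {\it Real bounds and quasisymmetric rigidity of multicritical circle maps}, Trans. Amer. Math. Soc. 370 (2018); arXiv:1511.09056.
\bibitem[EdFG]{EdFG} G. Estevez, E. de Faria, P. Guarino, {\it Beau bounds for multicritical circle maps}, Indag. Math. 29 (2018); arXiv:1611.00722.
\bibitem[EG]{EG} G. Estevez, P. Guarino, {\it Renormalization of bicritical circle maps}, arXiv:2202.03128.
\bibitem[ESY]{ESY} G. Estevez, D. Smania, M. Yampolsky, {\it Complex a priori bounds for multicritical circle maps with bounded type rotation number}, arXiv:2005.02377.
\bibitem[GY1]{GY1} I. Gorbovickis, M. Yampolsky, {\it Rigidity, universality, and hyperbolicity of renormalization for critical circle maps with non-integer exponents}, Ergodic Theory Dynam. Systems 40 (2020), 1282--1334.
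\bibitem[GY2]{GY2} I. Gorbovickis, M. Yampolsky, {\it Rigidity of analytic and smooth bi-cubic multicritical circle maps with bounded type rotation numbers}, Adv. Math. 481 (2025), 110541.
\bibitem[GdM]{GdM} P. Guarino, W. de Melo, {\it Rigidity of smooth critical circle maps}, J. Eur. Math. Soc. 19 (2017), 1729--1783.
\bibitem[GMdM]{GMdM} P. Guarino, M. Martens, W. de Melo, {\it Rigidity of critical circle maps}, Duke Math. J. 167 (2018), 2125--2188.
\bibitem[H]{H} M. Herman, {\it Conjugaison quasi-sym\'etrique des hom\'eomorphismes analytiques du cercle \`a des rotations}, manuscript.
\bibitem[KT]{KT} K. Khanin, A. Teplinsky, {\it Robust rigidity for circle diffeomorphisms with singularities}, Invent. Math. 169 (2007), 193--218.
\bibitem[KY]{KY} D. Khmelev, M. Yampolsky, {\it The rigidity problem for analytic critical circle maps}, Mosc. Math. J. 6 (2006), 317--351.
\bibitem[NV]{NV} S. Nag, A. Verjovsky, {\it ${\rm Diff}(S^1)$ and the Teichm\"uller spaces}, Comm. Math. Phys. 130 (1990), 123--138.
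\bibitem[Sw]{Sw} G. \'Swi\c{a}tek, {\it Rational rotation numbers for maps of the circle}, Comm. Math. Phys. 119 (1988), 109--128.
\bibitem[TT]{TT} L. Takhtajan, L.-P. Teo, {\it Weil--Petersson metric on the universal Teichm\"uller space}, Mem. Amer. Math. Soc. 183 (2006), no. 861.
\bibitem[Ya]{Ya} M. Yampolsky, {\it Renormalization horseshoe for critical circle maps}, Comm. Math. Phys. 240 (2003), 75--96.
\bibitem[Yoc]{Yoc} J.-C. Yoccoz, {\it Il n'y a pas de contre-exemple de Denjoy analytique}, C. R. Acad. Sci. Paris 298 (1984), 141--144.
\end{thebibliography}
\end{document}
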